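\documentclass[a4paper,11pt,leqno]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\PN{\mathbb{P}^{\beta}_N}
\def\EN{\mathbb{E}^{\beta}_N}
\def\E{\mathbf{E}}
\def\cH{\mathcal{H}}
\def\cD{\mathcal{D}}
\def\cM{\mathcal{M}}
\def\cA{\mathcal{A}}
\def\cR{\mathcal{R}}
\def\cW{\mathcal{W}}
\def\1{\mathbf{1}}
\def\bt{\mathbf{t}}
\def\dist{\mathrm{dist}}
\def\hal{\frac12}
\newcommand{\step}[2]{\smallskip\noindent\textbf{Step #1.} \textit{#2.}}

\begin{document}
\title{Wigner crystallization for $2$D Coulomb gases\\ on an arbitrarily weak substrate}
\author{Claude}
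\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We place the two-dimensional Coulomb gas in a smooth periodic potential with $q^2$ wells per particle. Both the amplitude and the period of the potential may be arbitrarily small. We prove that at any low enough, fixed temperature the microscopic point process has a thermodynamic limit, with no averaging and no extraction of subsequences. The limit is the uniform mixture of exactly $q^2$ mixing triangular crystals, which break the translation symmetry of the model. Linear statistics are Gaussian at every scale above the microscopic one, but their variance is strictly smaller than that of the homogeneous gas: the crystal is a dielectric, and we find the low temperature limit of its dielectric constant. The proof starts from the universal optimality of the triangular lattice and runs a renormalization group on a gas of labelled contours. The gas without substrate is not covered.
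\end{abstract}

\section{Introduction}
\subsection{General setting}
Let $\Lambda \subset \R^2$ be the triangular lattice whose cells have area $1$. For an integer $L$ we put $N = L^2$ particles on the torus $\T := \R^2/L\Lambda$, with law
\begin{equation}\label{Gibbs}
d\PN := \frac{1}{Z_{N,\beta}} \exp\Big(-\beta \sum_{i<j} g_L(x_i-x_j) - \beta \sum_{i} U(x_i)\Big)\, dx_1 \dots dx_N .
\end{equation}
Here $g_L$ is the periodic version of $g := -\log|\cdot|$, namely the solution with mean zero of $-\Delta g_L = 2\pi(\delta_0 - 1/N)$. The function $U$, called the \textit{substrate}, does not depend on $N$.

\begin{assumption}\label{ass}
For some power of two $q \geq 2$, the function $U$ is of class $C^3$ and is invariant under the translations of $\Lambda_0 := q^{-1}\Lambda$ and under the rotation of angle $\pi/3$. It vanishes on $\Lambda_0$, it is positive elsewhere, and $\nabla^2U(0) = \kappa\, \mathrm{Id}$ with $\kappa>0$.
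\end{assumption}

The basic example is $U(x) = \alpha \sum_G (1-\cos(qG\cdot x))$, where $G$ runs over the six shortest non-zero vectors of the dual lattice $\Lambda^*$ and $\alpha>0$ is as small as one likes.

\paragraph{Motivations.}
For $U=0$, \eqref{Gibbs} is the one-component plasma, seen in blown-up coordinates. It is expected to freeze near $\beta = 140$, see \cite{AJ,CLWH}. The large deviation principles of \cite{LS17,L17,AS} reduce its averaged microscopic behavior to the minimization of a free energy. Two questions are raised in \cite{L17}: whether the point process itself converges, without averaging, and whether the triangular lattice appears at low temperature. At zero temperature, the optimality of that lattice was recently established in \cite{OAI}, with the help of the reduction of \cite{PeS}.

\paragraph{The homogeneous gas.}
The known results at positive temperature do not see any freezing. Linear statistics are asymptotically Gaussian with variance $\frac{1}{2\pi\beta}\int|\nabla f|^2$ for every $\beta$ \cite{LS18,BBNY}, which expresses perfect screening, and the bulk limit points of the planar gas are translation invariant \cite{L24}. We refer to \cite{BL} for the fluid phase. Breaking of translation symmetry is known in dimension one and on cylinders \cite{Ku,AJJ}, where the interaction grows linearly.

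\paragraph{Periodic backgrounds.}
In the physics literature, a commensurate substrate is expected to pin a two-dimensional solid at low temperature \cite{NH}, and this is observed numerically for the lattice Coulomb gas \cite{FrT}. With one deep well per particle, a dielectric phase is predicted in \cite{CHP,ACJ}. This prediction has received new attention because \eqref{Gibbs} describes Laughlin states in ideal Chern bands \cite{MS}. On the rigorous side, the dielectric (Kosterlitz--Thouless) phase has been constructed for two-component gases with charge symmetry \cite{FS,MK,DH,Fa,BPR}, by perturbing around the vacuum. The gas \eqref{Gibbs} has no charge symmetry and has several ground states. Moreover its polarizability is large when $U$ is small.

\subsection{Preliminary notation and definitions}
We denote by $D(x,r)$ the disk of center $x$ and radius $r$. A point configuration $\omega$ is identified with its counting measure, and $|\omega|$ is its number of points. Configurations on $\T$ are also viewed as periodic configurations in $\R^2$. A \textit{local observable} is a bounded measurable function of the restriction of $\omega$ to some disk. The points of $\Lambda_0$ are called \textit{wells}, and the $q^2$ elements of $S := \Lambda_0/\Lambda$ are called \textit{labels}.

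\begin{defi}\label{def:correct}
Attach each particle to its nearest well. A well $y$ is $r$-correct with label $s$ if, among the wells of $D(y,10)$, those of $\Lambda+s$ have exactly one particle attached, lying within distance $r$, and the others have none.
\end{defi}

Two correct wells at distance at most $5$ have the same label.

\subsection{Statement of the results}
\begin{theo}\label{theo:main}
Under Assumption \ref{ass} there is $\beta_0 = \beta_0(U)$ such that the following holds for $\beta \geq \beta_0$. There exists a random point process $P$, invariant and mixing under the translations of $\Lambda$, whose translates $P^s$, $s \in S$, are mutually singular, and such that for every local observable $O$
\[
\lim_{N\to\infty} \EN[O] = \frac{1}{q^2}\sum_{s\in S} P^s[O].
\]
The $P$-probability that the origin is $\beta^{-9/20}$-correct with label $0$ tends to $1$ as $\beta\to\infty$.
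\end{theo}

\begin{theo}\label{theo:CLT}
For $\beta\geq\beta_0$ there exists $\varepsilon(\beta)\in(1,\infty)$ with the following property. Let $f\in C_c^\infty(\R^2)$, let $r = r_N\to\infty$, and assume that $f_r := f(\cdot/r)$ is supported in $D(0,L/4)$. Then $\sum_i f_r(x_i) - \int f_r$ converges in law to a centered Gaussian variable with variance
\[
\Big(1-\frac{1}{\varepsilon(\beta)}\Big)\frac{1}{2\pi\beta}\int_{\R^2}|\nabla f|^2 .
\]
Moreover $\varepsilon(\beta)\to 1+2\pi/\kappa$ as $\beta\to\infty$.
\end{theo}

The crystal has Bragg peaks which are not imposed by the substrate. They are absent at the Ginibre temperature, so that the model has a phase transition.

\begin{coro}\label{coro}
Let $G\in\Lambda^*\setminus q\Lambda^*$ and $\Sigma_r := (\pi r^2)^{-1}\sum_{x\in\omega\cap D(0,r)}e^{iG\cdot x}$.
\begin{enumerate}
\item For $\beta\geq\beta_0$ we have $\Sigma_r\to e^{iG\cdot s}\,\mathsf b_\beta(G)$ as $r\to\infty$, $P^s$-almost surely, where $\mathsf b_\beta(G)\to1$ as $\beta\to\infty$.
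\item For $\beta=2$, if $q$ divides $L$ and $1\leq r\leq L/4$, then $\EN|\Sigma_r|^2\leq Cr^{-2}$.
\end{enumerate}
\end{coro}

\paragraph{Comments and open questions.}
We do not prove that the homogeneous gas has a phase transition. Our $\beta_0$ is not uniform as $U\to0$, and for $U=0$ one expects only orientational order to survive. That problem remains open. We also work on a torus, and we do not treat the boundary of a droplet.

The only recent result that we use is Proposition \ref{prop:UO}, quoted from the preprint \cite{OAI}. It gives the minimal energy, and we derive from it the stability estimate that we need.

\subsection{Plan of the paper and sketch of the proof}
Section \ref{sec:def} contains the definitions. In Section \ref{sec:energy} we study the energy, in Section \ref{sec:first} we turn the Gibbs measure into a gas of polymers, and in Section \ref{sec:RG} we follow this gas through the scales. The theorems are proven in Section \ref{sec:concl}, and three auxiliary proofs are given in Section \ref{sec:add}. The argument has the following steps.
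\begin{enumerate}
\item We cut the interaction at a large distance $R$. The short-range part satisfies a Peierls condition, uniformly in $R$. The long-range part is represented by a Gaussian free field (the sine-Gordon transformation).
\item The small vibrations of the crystal, or phonons, are strongly coupled to this field. We apply two finite-range linear changes of variables, one to the phonons and one to the field, after which the harmonic theory cancels up to small errors. What is left is a dilute gas of labelled polymers in a free field. The price is a Gaussian growth of their weights, with a rate which is close to critical when $\kappa$ is small.
\item We integrate the field scale by scale and group the polymers into clusters. Charged polymers, which carry vacancies or interstitials, are suppressed by their logarithmic energy. Three coefficients of the neutral ones do not contract. We cancel them by tuning three parameters of the representation, one of which gives $\varepsilon(\beta)$.
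\end{enumerate}

The labelled contours come from Pirogov--Sinai theory \cite{PS}, and their coarse-graining is in the spirit of \cite{GKK}. The third step follows the method of Brydges and Yau \cite{BY,Br}. In particular, the complex translation used for charged terms is that of \cite{FS,DH}, and the idea of defining large field weights by Gaussian integration is taken from \cite{ABKM}. We use no block lattice. All the symmetries of the model are thus kept at every scale, and a single tuning works for the $q^2$ phases at once.

\section{Notations and main definitions}\label{sec:def}
We first fix $R$ large depending on $U$, and then take $\beta$ large depending on $R$. Constants $c, C$ depend only on $U$, and $C_R$ may also depend on $R$. The word \textit{rotation} refers to the angles multiple of $\pi/3$. We write $\hat f(p) = \int f(x)e^{-ip\cdot x}dx$ and
\[
\theta := \frac{2\pi}{\kappa+2\pi}\in(0,1).
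\]

\subsection{Splitting of the interaction}
Let $\rho_1$ be a smooth radial probability density supported in $D(0,1)$, and let $\rho_R := R^{-2}\rho_1(\cdot/R)$. Let $\Phi$ be the $\Lambda$-periodic solution with mean zero of $-\Delta\Phi = \sum_{a\in\Lambda}\rho_R(\cdot-a)-1$. By Poisson summation, $\Phi$ and its derivatives decay faster than any power of $R$. Fix a rotation invariant $\chi_0\in C_c^\infty$ whose $\Lambda$-translates sum to $1$, and put $\rho := \rho_R+\Delta(\chi_0\Phi)$. Then $\rho$ is supported in $D(0,R)$, and for every $n$
\begin{equation}\label{rho}
\sum_{a\in\Lambda}\rho(\cdot-a)=1,\qquad |\hat\rho(p)|\leq\frac{1}{1+cR^2|p|^2},\qquad |\hat\rho(p)|\leq \frac{C_n}{(1+R|p|)^{n}}.
\end{equation}
We let $g_< := g-g*\rho*\rho$. By Newton's theorem $g-g*\rho = (g-g*\rho_R)+2\pi\chi_0\Phi$ is supported in $D(0,R)$, hence $g_<$ is supported in $D(0,2R)$.

For a pair potential $w$ and a configuration $\omega$ on $\T$ with any number of points, let $\cW_w(\omega)$ be the energy per period of the periodic configuration, minus that of $\Lambda$. When $|\omega|=N$ we have
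\begin{equation}\label{split}
\sum_{i<j}g_L(x_i-x_j) = \cW_{g_<}(\omega)+\hal\iint g_L(x-y)(\rho*\omega-1)(x)(\rho*\omega-1)(y)\,dx\,dy+\text{const}.
\end{equation}

\subsection{Scales and Gaussian fields}
We set $J := \lceil\log R\rceil^2$, $\ell_{-1}:=0$, $\ell_0 := 10^3JR$, $\delta_0 := R^{-1/2}$, and
\[
m_k := \delta_k^{-1/1000},\qquad \ell_{k+1} := m_k\ell_k,\qquad \delta_{k+1} := m_k^{-1/2}\delta_k .
\]
Note that $\ell_k\geq m_k$, and that $e^{-cJ}$ is smaller than any power of $1/R$.

Fix a smooth radial function $\mathsf u$ supported in $D(0,1)$, with $\hat{\mathsf u}\geq0$ and $\mathsf u(0)=1$. Let $(\zeta_k)_{k\geq-1}$ be independent centered Gaussian fields with covariances
\[
\mathsf C_k(x) := \int_{\ell_k}^{\ell_{k+1}}\mathsf u(x/t)\,\frac{dt}{t}.
\]
The range of $\mathsf C_k$ is $\ell_{k+1}$ and $\sum_k\hat{\mathsf C}_k = 2\pi/|p|^2$. For $k\geq0$ and $j\geq1$ we have $\mathsf C_k(0)=\log m_k$ and $|\nabla^j\mathsf C_k|\leq C_j\ell_k^{-j}$. On $\T$ the covariances are periodized. The sum $\zeta_{\geq k} := \sum_{j\geq k}\zeta_j$ is defined modulo constants, and $\zeta_{\geq-1}$ is the free field with covariance $g_L$. Gaussian expectations are denoted by $\E$, and $\|\cdot\|_{(k)}$ is the Cameron--Martin norm of $\zeta_k$.

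For a set $X$ we define the quadratic forms
\begin{align*}
E_{-1}^X(\psi) &:= \int_X \Big(\frac{\theta}{2\pi}|\nabla\rho*\psi|^2+J^{-2}\sum_{j=1}^5R^{2j-2}|\nabla^j\rho*\psi|^2\Big),\\
E_k^X(\psi) &:= \frac{1}{\log m_k}\int_X\sum_{j=1}^5\ell_k^{2j-2}|\nabla^j\psi|^2\qquad(k\geq0),\\
Q_k^X(\psi) &:= \sup_{\eta_{-1},\dots,\eta_{k-1}}\Big[\sum_{j=-1}^kE_j^X(\psi+\eta_j+\dots+\eta_{k-1})-\sum_{j=-1}^{k-1}\|\eta_j\|_{(j)}^2\Big].
\end{align*}

\begin{lem}\label{lem:reg}
The forms $Q_k^X$ and $\tilde Q_k^X := Q_{k+1}^X-E_{k+1}^X$ are non-negative and increase with $X$. For $k\geq0$, $Q_k^X$ is additive over sets at mutual distance at least $8\ell_k$, and if $X$ is a union of $n$ disks of radius $\ell_k$ then
\[
\E\, e^{\hal Q_k^X(\psi+\zeta_k)}\leq C^ne^{\hal\tilde Q_k^X(\psi)},\qquad \E\, e^{\hal Q_k^X(\zeta_{\geq k})}\leq C^n .
\]
\end{lem}
The proof is in Section \ref{sec:proofreg}.

\subsection{Polymers}
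A \textit{polymer} $\gamma$ at scale $k$ consists of two things. The first is a finite multiset of $n(\gamma)\geq1$ wells, its \textit{centers}, which is connected when centers at distance at most $10\ell_k$ are joined. The union $X_\gamma$ of the open disks of radius $\ell_k$ around the centers is its \textit{support}. The second is a locally constant function from $\partial X_\gamma$ to $S$. The polymer with one center $y$ and label $s$ is written $(y,s)$ and is called \textit{simple}. Two polymers are \textit{compatible} if their sets of centers are more than $10\ell_k$ apart.

An \textit{activity} $K$ associates to each $\gamma$ an analytic function $K(\gamma,\psi)$ of the restriction of a smooth field $\psi$ to $X_\gamma$. On $\T$ it defines
\begin{equation}\label{FK}
F_K(\psi) := \sum_{\{\gamma_i\}\text{ compatible}}\nu(\{\gamma_i\})\prod_iK(\gamma_i,\psi),
\end{equation}
where $\nu$ counts the locally constant maps from $\T\setminus\bigcup_iX_{\gamma_i}$ to $S$ which extend the boundary labels. Thus $\nu=q^2$ for the empty family and $\nu\in\{0,1\}$ otherwise.

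Fix $H$ with $\ell_k^j|\nabla^j\mathsf C_k|\leq H/4$ for $1\leq j\leq3$ and $k \geq 0$. We put
\[
\|K(\gamma)\|_k := \sup_{\psi,h}|K(\gamma,\psi+h)|\,e^{-\hal Q_k^{X_\gamma}(\psi)},
\]
where $\psi$ is real, and $h$ is complex with $|\mathrm{Im}\,h|\leq H$ and $\ell_k^j|\nabla^jh|\leq H$ on $X_\gamma$ for $1\leq j\leq3$. We then let
\[
\|K\|_k := \sup_y\sum_{\gamma\text{ with a center in }D(y,\ell_k)}\delta_k^{-1-(n(\gamma)-1)/10}\,\|K(\gamma)\|_k .
\]

Activities will be defined by the same formulas on $\R^2$ and on $\T$. We call $K$ \textit{symmetric} if
\begin{enumerate}
\item it is covariant under rotations and under translations by $\Lambda_0$, acting on centers, labels and fields;
\item $K(\gamma,-\psi)$ is the complex conjugate of $K(\gamma,\psi)$ for real $\psi$;
\item on $\R^2$ it is invariant under $\psi\mapsto\psi+2\pi/\mathsf q$, for some fixed $\mathsf q\geq4$.
\end{enumerate}

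We will sum over clusters with the usual tree bound.
\begin{lem}\label{lem:tree}
Consider objects $o$, each having $n(o)$ points and a weight $a(o)\geq0$. Two objects are adjacent if they have points within distance $r$. Assume that for each $y$ the sum of $e^{n(o)}a(o)$ over the objects with a point within distance $r$ of $y$ is at most $1$. Then the sum of $\prod a(o)$, over the finite families which form a connected set together with a given object $o_0$, is at most $e^{n(o_0)}$.
\end{lem}
\begin{proof}
Bound the sum by a sum over trees rooted at $o_0$, and use induction on their depth. The subtrees attached to the root contribute at most $\exp(\sum_{o\sim o_0}a(o)e^{n(o)})\leq e^{n(o_0)}$.
\end{proof}

\section{Preliminary considerations on the energy}\label{sec:energy}
\subsection{A Peierls estimate}
We use the following case of \cite[Theorem 1.1]{OAI}.
\begin{prop}[Universal optimality]\label{prop:UO}
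Let $w(x)$ be a non-negative, completely monotone function of $|x|^2$. Among periodic configurations of density one, $\Lambda$ minimizes the energy per particle for the pair potential $w$.
\end{prop}

Let $d$ be the minimal distance in $\Lambda$. Fix $r_0\in(0,d/10q)$ such that no distance between wells lies in $(d-10r_0,d)$. A well is \textit{defective} if it is not $r_0$-correct. With $n_y$ the number of particles attached to $y$, we let
\[
\cD(\omega) := \sum_{x\in\omega}\dist(x,\Lambda_0)^2+\sum_{y\text{ defective}}(1+n_y)^2 .
\]

\begin{prop}\label{prop:Peierls}
For $R$ large there is $\mu\in\R$ such that, for every $L$ and every configuration $\omega$,
\begin{equation}\label{Peierls}
\cH(\omega) := \cW_{g_<}(\omega)+\sum_{x\in\omega}U(x)-\mu(|\omega|-N)\geq c\,\cD(\omega).
\end{equation}
\end{prop}

\begin{proof}
Let $w_t(x) := \int_0^te^{-|x|^2/4t'}\frac{dt'}{2t'}$, so that $\hat w_t = 2\pi(1-e^{-t|p|^2})/|p|^2$.

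\step{1}{Varying the number of points}
Let $w$ be $w_t$, or $w_t-w_{t'}$ with $t'<t$, and let $e_w(n) := \frac n2\sum_{a\in\Lambda\setminus0}w(a/\sqrt n)$. By scaling, Proposition \ref{prop:UO} gives $\cW_w(\omega)\geq N(e_w(|\omega|/N)-e_w(1))$. Since $w$ is convex in $|x|^2$, the function $e_w$ is convex. Hence
\begin{equation}\label{tangent}
\cW_w(\omega)-e_w'(1)(|\omega|-N)\geq0 .
\end{equation}

\step{2}{Close pairs}
Let $\mathcal P(\omega)$ be the number of pairs at distance at most $d-r_0$. Fix $t_0$ so small that the value $c_0$ of $w_{t_0}$ at distance $d-r_0$ is at least $2e'_{w_{t_0}}(1)$. Removing a particle which belongs to $j\geq1$ close pairs lowers the left-hand side of \eqref{tangent}, for $w=w_{t_0}$, by at least $jc_0/2$. We remove such particles until none is left, and apply \eqref{tangent} to what remains. Adding \eqref{tangent} for $w_t-w_{t_0}$, we obtain for all $t\geq t_0$
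\begin{equation}\label{close}
\cW_{w_t}(\omega)-e_{w_t}'(1)(|\omega|-N)\geq \tfrac{c_0}{2}\,\mathcal P(\omega).
\end{equation}

\step{3}{Packing}
Delete the particles which are in a close pair or at distance more than $r_0$ from $\Lambda_0$. There are at most $C(\mathcal P+\sum U)$ of them. Move the others to their wells. By the choice of $r_0$, the resulting configuration $\omega'$ has minimal distance at least $d$.

By a classical result \cite{FT}, each Voronoi cell of $\omega'$ has area at least $1$, with equality only for the regular hexagon of inradius $d/2$. Cells of area at most $2$ have finitely many possible shapes, because $\omega'\subset\Lambda_0$. The total area of the non-regular cells is thus at most $C(N-|\omega'|)$.

Since $2$ is prime in the Eisenstein integers, every vector of $\Lambda_0$ of length $d$ is in $\Lambda$. So a well is $r_0$-correct as soon as there is no deleted particle and no non-regular cell within distance $20$. Moreover $\sum_yn_y(n_y-1)\leq2\mathcal P$ and $U\geq c\,\dist(\cdot,\Lambda_0)^2$. Altogether
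\[
c\,\cD(\omega)\leq N-|\omega|+C\Big(\mathcal P(\omega)+\sum_{x\in\omega} U(x)\Big).
\]
Together with \eqref{close}, this proves \eqref{Peierls} with $w_t$ in place of $g_<$, with a constant $c_1$ independent of $t\geq t_0$.

\step{4}{Changing the cut-off}
Let $\vartheta$ be a smooth radial function with values in $[0,1]$, supported in $D(0,1)$ and equal to $1$ near $0$. Write $g_<-w_t = w'+w''$ with
\[
\hat w' := 2\pi\vartheta\,\frac{e^{-t|p|^2}-\hat\rho^2}{|p|^2},\qquad \hat w'' := 2\pi(1-\vartheta)\frac{e^{-t|p|^2}-\hat\rho^2}{|p|^2}.
\]
By \eqref{rho}, $\hat w'\geq0$ when $R$ is large depending on $t$. Also $\hat w'$ vanishes on $\Lambda^*\setminus0$. We expand the energy in Fourier series, keep the zero mode, and use $|\omega|^2\geq2N|\omega|-N^2$. This gives
\[
\cW_{w'}(\omega)\geq\big(\hat w'(0)-\tfrac12 w'(0)\big)(|\omega|-N).
\]
On the other hand $w''\to0$ in the Schwartz space as $t,R\to\infty$. By Lemma \ref{lem:small} below, we may fix $t$ so that $|\cW_{w''}|\leq\frac{c_1}{2}\cD$ for all large $R$.
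\end{proof}

\subsection{The harmonic approximation}
Let $\cM$ be the Hessian of $\cH$ at $\Lambda$ with respect to the displacements of the particles. It is a convolution operator on $\ell^2(\Lambda,\R^2)$ with range $2R$, and it is the same for all the ground states $\Lambda+s$.

\begin{lem}\label{lem:M}
Uniformly in $R$ we have $c\leq\cM\leq C$, $\sum_a|a||\cM_{0a}|\leq CR$, and
\[
\hat\cM(p) = \kappa+2\pi(1-\hat\rho(p)^2)\frac{p\otimes p}{|p|^2}+O(|p|^2).
\]
\end{lem}
\begin{proof}
The lower bound follows from \eqref{Peierls}, and the bound on the first moment from $|\nabla^2g_<(x)|\leq C|x|^{-2}$. We have $\hat\cM(p) = \kappa+\sum_{a\neq0}\nabla^2g_<(a)(1-\cos p\cdot a)$. Write $g_<=w_1+w$. The contribution of $w_1$ is $O(|p|^2)$. By Poisson summation, that of $w$ is
\[
\sum_{G\in\Lambda^*}\big(\hat w(p+G)(p+G)^{\otimes2}-\hat w(G)G^{\otimes2}\big),\qquad \hat w = 2\pi\,\frac{e^{-|p|^2}-\hat\rho^2}{|p|^2}.
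\]
In the Brillouin zone, the terms $G\neq0$ sum to an even function which vanishes at $0$ and has bounded second derivatives. The term $G=0$ gives the stated formula, and the upper bound follows.
\end{proof}

\section{A polymer representation at the first scale}\label{sec:first}
In this section $\ell=\ell_0$, $L\geq100\ell$, and $o(1)$ refers to $\beta\to\infty$ with $R$ fixed.

\subsection{The sine-Gordon transformation}
Let $\bt=(t_1,t_2,t_3)\in\R^3$ with $|\bt|\leq\delta_0^{1.02}$. Let $\mathsf T$ be the Taylor polynomial of degree $J$ of $x\mapsto\sqrt{1-\theta x}$ at $0$. We define a convolution operator $T$, of range $2JR$, by
\[
\hat T := \mathsf T(\hat\rho^2)+t_3\hat\rho^2,\qquad \tau := \hat T(0)=\sqrt{1-\theta}+t_3+O(e^{-cJ}).
\]
We have $\hat T\geq c$ and $1-\hat T^2=\hat\rho^2(\theta+\hat B)$, where $B$ has range $4JR$ and $|\hat B|\leq C(|\bt|+e^{-cJ})$.

For a bounded function $O$ of $\omega$, and a fugacity $z>0$ chosen below, let
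\begin{equation}\label{FO}
F^O(\psi) := e^{\frac{1}{4\pi}\int\nabla\psi\cdot(1-T^2)\nabla\psi}\int O(\omega)\,z^{|\omega|}\,e^{-\beta\cH(\omega)+i\sqrt\beta\int(\rho*\omega-1)T\psi}\,d\omega,
\end{equation}
where $d\omega=\sum_n\frac{1}{n!}dx_1\dots dx_n$. Let $\Psi$ be the free field plus an independent constant, uniform modulo $2\pi/\mathsf q$, where $\mathsf q := \tau\sqrt\beta$. Working one Fourier mode at a time, we see that $T\Psi$ is a free field under the law of $\Psi$ tilted by the first factor of \eqref{FO}. Averaging over the constant imposes $|\omega|=N$. Hence, by \eqref{split},
\begin{equation}\label{SG}
\EN[O] = \frac{\E F^O(\Psi)}{\E F^1(\Psi)} .
\end{equation}

\begin{prop}\label{prop:first}
For a suitable $z$ there are a constant $Z>0$ and a symmetric activity $K_0$, depending continuously on $\bt$, such that $\|K_0\|_0\leq1$ and $\E F^1(\psi+\zeta_{-1}) = Z F_{K_0}(\psi)$.
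\end{prop}

\subsection{Proof of Proposition \ref{prop:first}}\label{sec:prooffirst}
We write $\varphi := \rho*\psi$, $\phi := T\varphi$ and $b := \beta^{1/20}$. Up to a constant, the first factor of \eqref{FO} is $\exp\int_\T\mathsf e$, with
\[
\mathsf e := \tfrac{1}{4\pi}\nabla\varphi\cdot(\theta+B)\nabla\varphi+t_1\ell^{-2}+it_2\Delta\varphi .
\]

\step{1}{Contours}
Let $I$ be the set of wells which are not $b\beta^{-1/2}$-correct, and let $\Omega$ be the set of occupied wells outside $I$. The particle attached to $a\in\Omega$ is written $a+\beta^{-1/2}u_a$, with $|u_a|\leq b$. Moving it within this disk changes neither $I$ nor $\Omega$.

A \textit{contour} $\Gamma$ is a connected component of $I$, where wells within distance $10\ell$ are joined, together with the particles attached to it and the labels of the correct wells within distance $6\ell$. Correctness is a local property. So a configuration is the same as a family of mutually distant contours, a matching choice of labels, and the variables $(u_a)_{a\in\Omega}$.

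Let $|\Gamma|$ be the number of wells of $I$ and of particles in $\Gamma$, and let $\cD(\Gamma)$ be their contribution to $\cD$. A well of $I$ is either defective, or within distance $11$ of a particle lying more than $b\beta^{-1/2}$ away from $\Lambda_0$. Therefore
\begin{equation}\label{cost}
\beta\cD(\Gamma)\geq cb^2|\Gamma| .
\end{equation}

A site $a\in\Omega$ is \textit{far} if $\dist(a,I)>\ell/10$, and \textit{near} otherwise. For $a$ far, $C_a$ denotes its hexagonal cell in $a+\Lambda$. These cells are disjoint, and what they do not cover splits into neighborhoods $C_\Gamma$ of the contours. Let $\cM_\Omega$ be the restriction to $\Omega$ of the direct sum of the copies of $\cM$ on the lattices $\Lambda+s$. We still have $c\leq\cM_\Omega\leq C$.

Expanding the energy of each far particle to second order, we get
\begin{equation}\label{expand}
\beta\cH(\omega) = \hal\langle u,\cM_\Omega u\rangle+\sum_{a\text{ far}}\alpha_a(u)+\sum_\Gamma W_\Gamma(u).
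\end{equation}
Here $\alpha_a$ is a Taylor remainder, of range $3R$ and size $C_Rb^3\beta^{-1/2}=o(1)$. Away from $I$ the linear terms cancel, and so do the constant ones once the multiple of $N$ in $\cH$ is spread uniformly over $\T$. Thus $W_\Gamma$ depends only on $\Gamma$ and on the $u_a$ within distance $\ell/5$ of it. Likewise
\begin{equation}\label{phase}
\sqrt\beta\int(\rho*\omega-1)T\psi = \sum_{a\in\Omega}\big(\nabla\phi(a)\cdot u_a+\alpha'_a\big)+\sqrt\beta\sum_\Gamma\int\varrho_\Gamma\, T\psi,
\end{equation}
with $|\alpha_a'|\leq b^2\beta^{-1/2}\sup_{D(a,1)}|\nabla^2\phi|$. The function $\sum_\Gamma\varrho_\Gamma$ is $\rho*\omega-1$ evaluated at $u=0$. By \eqref{rho} it vanishes at distance more than $R+2$ from $I$, and $\varrho_\Gamma$ is its part near $\Gamma$.

For a bounded contour in $\R^2$ with exterior label $s$, $\varrho_\Gamma$ is the convolution of $\rho$ with the difference between $\Lambda+s$ and a finite modification of it. Hence $\int\varrho_\Gamma\in\Z$. For any contour, moving its particles to their wells shows that\[
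\|\varrho_\Gamma\|_{L^1}\leq C_R\sum_{x\in\Gamma}\dist(x,\Lambda_0)+C_R\sum_{y\in\Gamma\text{ defective}}(1+n_y),
\]
and therefore
\begin{equation}\label{charge}
\sqrt\beta\,\|\varrho_\Gamma\|_{L^1}\leq o(1)\,\big(\beta\cD(\Gamma)+b^2|\Gamma|\big) .
\end{equation}

\step{2}{Making the phonons independent}
Choose $\lambda_*$ and $\vartheta<1$, independent of $R$, such that $Y := 1-\cM_\Omega/\lambda_*$ and $1-[\kappa,\kappa+2\pi]/\lambda_*$ lie between $0$ and $\vartheta$. Let $\mathsf P$ be the Taylor polynomial of degree $J$ of $x\mapsto(\lambda_*(1-x))^{-1/2}$, and set
\[
\cA := \mathsf P(Y),\qquad u = \cA\xi,\qquad v := \cA(\nabla\phi|_\Omega).
\]
The operator $\cA$ is symmetric and invertible, has range $2JR$, and $\|\cA\cM_\Omega\cA-1\|\leq Ce^{-cJ}$.

The polynomial $\mathsf P$ stays away from zero on $|x|\leq\sqrt\vartheta$, so $\log\mathsf P(x)=\sum_np_nx^n$ with $|p_n|\leq C\vartheta^{-n/2}$. In $\log\det\cA=\sum_np_n\mathrm{tr}\,Y^n$, the terms $n\leq J$ give $\sum_{a\in\Omega}d_a$. Here $|d_a|\leq C$, and $d_a$ takes a fixed value $\bar d$ when $a$ is far. For $n>J$ we write $Y^n$ as a product of $j=\lceil n/J\rceil$ powers of degree at most $J$, and expand the trace over closed paths $\pi=(a_1,\dots,a_j)$ with steps of length at most $2JR$. This yields
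\begin{equation}\label{det}
\log\det\cA = \sum_{a\in\Omega}d_a+\sum_\pi w_\pi,\qquad |w_\pi|\leq e^{-cJj},
\end{equation}
where $w_\pi$ depends on $\Omega$ only within distance $\ell/100$ of $\pi$. We choose $z := \beta e^{-\bar d}/2\pi$.

Put $\mathsf r_a := \hal v_a\cdot v_a+\hal\xi_a\cdot((\cA\cM_\Omega\cA-1)\xi)_a$. The integrand of $F^1$ is now, up to a constant,
\begin{equation}\label{product}
\prod_{a\in\Omega}\Big(e^{-\hal|\xi_a|^2+iv_a\cdot\xi_a+\hal v_a\cdot v_a}\frac{d\xi_a}{2\pi}\Big)\prod_{a\text{ far}}e^{V_a}\prod_{a\in\Omega}(1+f_a)\prod_\pi e^{w_\pi}\prod_\Gamma\mathcal Y_\Gamma .
\end{equation}
Each factor of the first product has integral $1$. With $\alpha_a := 0$ for $a$ near, the other factors are
\begin{align*}
V_a &:= \int_{C_a}\mathsf e-\mathsf r_a,\\
1+f_a &:= \1\{|u|\leq b\text{ on }D(a,3R)\}\,e^{-\alpha_a+i\alpha_a'},\\
\mathcal Y_\Gamma &:= \1\{|u|\leq b\text{ within }\ell/4\text{ of }\Gamma\}\,z^{j_\Gamma}\exp\Big(-W_\Gamma+i\sqrt\beta\!\int\!\varrho_\Gamma T\psi+\int_{C_\Gamma}\!\mathsf e+\!\!\sum_{a\text{ near }\Gamma}\!\!(d_a-\bar d-\mathsf r_a)\Big),
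\end{align*}
where $j_\Gamma$ is the number of particles of $\Gamma$.

\step{3}{The harmonic theory cancels}
Let
\[
\mathcal Q_a := \int_{D(a,\ell/10)}\sum_{j=1}^5R^{2j-2}|\nabla^j\varphi|^2,\qquad \Xi_a := \sum_{|a'-a|\leq\ell/50}|\xi_{a'}|^2 .
\]
The main term of $\hat\cM(p)$ in Lemma \ref{lem:M} has the eigenvector $p$, with eigenvalue $(\kappa+2\pi)(1-\theta\hat\rho^2)$. Hence, for the perfect lattice,
\[
\big|\hat\cA(p)\,\hat T(p)\,p-(\kappa+2\pi)^{-1/2}p\big|\leq C(|p|^2+|\bt|+e^{-cJ})\,|p| .
\]
Let $a$ be far. We subtract from $\varphi$ its mean on $D(a,\ell/10)$, cut it off smoothly outside $D(a,\ell/20)$, and use the Cauchy--Schwarz inequality in Fourier space. This gives
\[
|v_a-(\kappa+2\pi)^{-1/2}\nabla\varphi(a)|\leq J^C(R^{-1}+|\bt|)R^{-1}\mathcal Q_a^{1/2}.
\]
The term $B\nabla\varphi$ is bounded in the same way, and $|\nabla^j\varphi|\leq CR^{-j}\mathcal Q_a^{1/2}$ on $C_a$ for $j\leq3$. Since $\frac{1}{2(\kappa+2\pi)}=\frac{\theta}{4\pi}$, the leading terms of $V_a$ cancel. With $\eta := J^C(R^{-1}+|\bt|)$ we obtain, for complex $\xi$ and $\psi$ as well,
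\begin{equation}\label{V}
\Big|\hal v_a\cdot v_a-\frac{\theta}{4\pi}\int_{C_a}\nabla\varphi\cdot\nabla\varphi\Big|+|V_a|\leq\eta\,\ell^{-2}\big(1+\mathcal Q_a+\ell^{-4}\,\Xi_a\big).
\end{equation}
We also have $\sum_{|a'-a|\leq\ell/50}|v_{a'}|^2\leq J^C\mathcal Q_a$ for every $a \in \Omega$.

Next, $|u_{a'}|>b$ for some $a'\in D(a,3R)$ implies $\Xi_a\geq cb^2$. So for real $\xi$, and fields $\psi+h$ as in the definition of the norm,
\begin{equation}\label{f}
|f_a|\leq o(1)\exp\big(\ell^{-3}(\mathcal Q_a+\Xi_a)\big).
\end{equation}

\step{4}{The weight of a contour}
We claim that, if $|u|\leq b$ within distance $\ell/4$ of $\Gamma$,
\begin{equation}\label{W}
W_\Gamma(u)\geq c\beta\cD(\Gamma)-\frac{1-c}{2}\sum_{\dist(a,\Gamma)\leq\ell/3}|\xi_a|^2 .
\end{equation}
Let $\chi$ be equal to $1$ within distance $\ell/5$ of $\Gamma$ and to $0$ beyond $\ell/4$, with $0\leq\chi\leq1$ and $|\nabla\chi|\leq C/\ell$. Then $W_\Gamma(u)=W_\Gamma(\chi u)$.

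We first build a configuration containing only copies of $\Gamma$. Consider a connected component of the lift to $\R^2$ of the closed $5\ell$-neighborhood of $\Gamma$. Each component of its complement has a connected boundary, along which the label is constant, and we fill it with the corresponding lattice. The lifted set is bounded, or is a periodic subset of a strip, or is doubly periodic. In the first two cases we repeat it with a large period taken in $\Lambda_0$, chosen in the second case so that the labels between consecutive strips agree. We obtain a configuration on some torus, whose contours are translates of lifts of $\Gamma$. We give it the displacements $\chi u$ around each of them.

Applying \eqref{Peierls}, \eqref{cost} and \eqref{expand} to this configuration, we find
\[
W_\Gamma(u)\geq c\beta\cD(\Gamma)+c|\chi u|^2-\hal\langle\chi u,\cM_\Omega\chi u\rangle\geq c\beta\cD(\Gamma)-\frac{1-c}{2}\langle\chi u,\cM_\Omega\chi u\rangle .
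\]
By Lemma \ref{lem:M} and Schur's test, $\|[\chi,Y]\|\leq CR/\ell\leq C/J$, hence $\|[\chi,\cA]\|\leq C/J$. Since $\chi u=\cA\chi\xi+[\chi,\cA]\xi$, the last scalar product is at most $(1+C/J)\sum_{\dist(a,\Gamma)\leq\ell/3}|\xi_a|^2$. This proves \eqref{W}.

\step{5}{Clusters}
In \eqref{product} we expand the products over $V_a$, $f_a$ and $w_\pi$. We obtain a sum over families of \textit{items} of four kinds: the factors $e^{V_a}-1$ and $f_a$, with center $a$; the factors $e^{w_\pi}-1$, whose centers are the points of $\pi$; and the contours, whose centers are their wells of $I$. An item records the labels at its centers. Contours and factors $f_a$ are called \textit{rough}.

We group the items into clusters by joining centers within distance $10\ell$. A cluster defines a polymer $\gamma$, and it involves $\Omega$, $\xi$ and $\psi$ only inside $X_\gamma$. The integrals over $\xi$, over the particles of the contours and over $\zeta_{-1}$ therefore factorize. We let $K_0(\gamma)$ be the sum of the resulting factors over the clusters that define $\gamma$. This gives the announced identity. Every operation was covariant, the terms odd in $\psi$ come with a factor $i$, and $\int\varrho_\Gamma\in\Z$ on $\R^2$. So $K_0$ is symmetric.

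It remains to bound a cluster with $n$ centers, $n'$ of which belong to rough items. Let $X$ be its support and $X'$ the support of its rough items. Let $\Omega'$ be the set of sites within distance $\ell/2$ of a rough center. For $a\notin\Omega'$ the integrand is entire in $\xi_a$, and we shift $\xi_a$ by $iv_a$. The measure of $\xi_a$ becomes the standard Gaussian one, and by Step 3 the bound \eqref{V} is preserved. For $a\in\Omega'$ we take absolute values. The factor $e^{\hal v_a\cdot v_a}$ then cancels against $\mathcal Y_\Gamma$ if $a$ is near, and is bounded by \eqref{V} if $a$ is far. The complex field $h$ contributes through \eqref{charge}, and through terms linear in $\xi$ and $\nabla\varphi$ which Young's inequality absorbs at a cost $C_R^{n'}$.

For the factors $e^{V_a}-1$, we cut the plane into squares of side $\ell$, for the purpose of this estimate only. We use \eqref{V} and the inequality $x^j\leq j!\,\sigma^{-j}e^{\sigma x}$ with $\sigma=cJ^{-2}$. By \eqref{cost}, \eqref{charge}, \eqref{f} and \eqref{W}, the integrand is then bounded by the product of the following weights:
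\begin{itemize}
\item $j!\,(J^C\eta\ell^{-2})^j$ for each square containing $j$ items $e^{V_a}-1$;
\item $o(1)$ for each $f_a$, and $2e^{-cJj}$ for each path of length $j$;
\item $e^{-cb^2|\Gamma|}$ for each contour;
\item the Gaussian weight
\[
\exp\Big(\frac{1-c}{2}\sum_{a\in\Omega'}|\xi_a|^2+\ell^{-2}\sum_{a\in\Omega\cap X}|\xi_a|^2+\frac{\theta}{4\pi}\int_{X'}|\nabla\varphi|^2+\frac{J^{-2}}{2}\int_X\sum_{j=1}^5R^{2j-2}|\nabla^j\varphi|^2\Big).
\]
\end{itemize}
The integral of the last weight over $\xi$ costs $C^nC_R^{n'}$. Its part involving $\psi$ is $e^{E/2}$, for a quadratic form $E\leq E_{-1}^X$ with $\E E(\zeta_{-1})\leq Cn+C_Rn'$. By \eqref{gauss} below, its integral over $\zeta_{-1}$ is at most $C^nC_R^{n'}e^{\hal Q_0^X(\psi)}$.

Finally we multiply by $(C/\delta_0)^nC_R^{n'}$ and sum. A square contributes at most
\[
\sum_{j\geq1}\binom{C\ell^2}{j}\,j!\,\Big(\frac{J^C\eta}{\delta_0\ell^{2}}\Big)^j\leq J^C\delta_0^{0.02}.
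\]
The paths through a given square contribute at most $\sum_{j\geq2}(C\ell^2\delta_0^{-1}e^{-cJ})^j$, and the rough items contribute $o(1)$. Lemma \ref{lem:tree} gives $\|K_0\|_0\leq1$. All the bounds are uniform in $\bt$, and continuity follows by dominated convergence. \qed

\section{Going through the scales}\label{sec:RG}
When $k$ is fixed we write $\ell,m,\delta,\zeta$ for $\ell_k,m_k,\delta_k,\zeta_k$, and $\ell',\delta'$ for $\ell_{k+1},\delta_{k+1}$. On $\T$ we only use the scales with $\ell_k\leq L/100$. For these, the activities of simple polymers are the same as on $\R^2$.

\subsection{The renormalization map}
Fix a finitely supported, rotation invariant probability $\varpi$ on $\Lambda_0$ whose image in $S$ is uniform. For each polymer $\gamma$ at scale $k$, choose uniformly at random a maximal $\ell'/4$-separated subset of its centers, and translate it by a vector of law $\varpi$. We call the result a \textit{net} of $\gamma$. If the net has at least two points, then each of them has at least $m/100$ centers within distance $\ell'/8$. So its cardinality $n'$ satisfies
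\begin{equation}\label{net}
n'-1\leq(n(\gamma)-1)/4 .
\end{equation}

Given a compatible family, choose the nets independently, and form clusters by joining net points within distance $10\ell'$. The net points of a cluster are the centers of a polymer $\gamma'$ at scale $k+1$, whose support contains the old supports. We define $K_{k+1}(\gamma',\psi)$ as the sum of
\[
\E\prod_iK_k(\gamma_i,\psi+\zeta)
\]
over the clusters with these centers, weighted by the probability of their nets. We only keep the clusters for which the labels on $\partial X_{\gamma'}$ and on the $\partial X_{\gamma_i}$ extend to a locally constant function on $\overline{X_{\gamma'}}\setminus\bigcup_iX_{\gamma_i}$. A cluster satisfies this for at most one choice of labels on $\partial X_{\gamma'}$.

Polymers in distinct clusters are automatically compatible, and $\zeta$ has range $\ell'$. Hence
\begin{equation}\label{RG}
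\E F_{K_k}(\psi+\zeta_k) = F_{K_{k+1}}(\psi).
\end{equation}
Symmetry is preserved. We write $K_{k+1}=K^{\mathrm{lin}}+K^{\mathrm{rest}}$, where $K^{\mathrm{lin}}$ comes from the clusters reduced to one simple polymer:
\[
K^{\mathrm{lin}}((y,s),\psi) = \sum_x\varpi(x)\,\E K_k((y+x,s),\psi+\zeta).
\]

\begin{lem}\label{lem:rest}
If $\|K_k\|_k\leq1$ then $\|K^{\mathrm{rest}}\|_{k+1}\leq\delta^{1/20}$.
\end{lem}
\begin{proof}
Consider a cluster of $p$ polymers with $n_1,\dots,n_p$ centers, and let $n=\sum n_i\geq2$. By Lemma \ref{lem:reg} its norm is at most $C^n\prod_i\|K_k(\gamma_i)\|_k$. By \eqref{net} it has $n'\leq p+(n-p)/4$ new centers. Since $\delta'\geq\delta^{1.01}$,
\[
\delta'^{\,-1-(n'-1)/10}\prod_i\delta^{1+(n_i-1)/10}\leq\delta^{-0.08+0.07n}.
\]
We apply Lemma \ref{lem:tree} to the polymers equipped with a net, with weights
\[
(Cm^2)^{-n_i}\,\delta^{-1-(n_i-1)/10}\,\|K_k(\gamma_i)\|_k
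\]
multiplied by the probability of the net. The total is at most $\delta^{-0.08}(Cm^2\delta^{0.07})^2=C\delta^{0.056}$.
\end{proof}

\subsection{Simple polymers}
A $2\pi/\mathsf q$-periodic function $K(\psi)$ is the sum of its Fourier components $K^{(e)}$, $e\in\mathsf q\Z$. These satisfy $K^{(e)}(\psi+x)=e^{iex}K^{(e)}(\psi)$ for constant $x$, and their norms are at most that of $K$.

\begin{lem}\label{lem:contract}
Let $K(\psi)$ be such a function on $D(y,\ell)$ with norm at most $1$, and let $\tilde K(\psi) := \E K(\psi+\zeta)$. At scale $k+1$, on any disk of radius $\ell'$ whose center is within distance $C$ of $y$, we have
\begin{align*}
\tilde K(\psi) &= \tilde K^{(0)}(0)+O(m^{-1}\log m)\\
&= \tilde K^{(0)}(0)+a_1\cdot\ell\nabla\psi(y)+a_2\cdot\ell^2\nabla^2\psi(y)+a_3\cdot(\ell\nabla\psi(y))^{\otimes2}+O(m^{-3}\log^2m).
\end{align*}
The $a_i$ are Taylor coefficients of $\tilde K^{(0)}$ at $0$. They and $\tilde K^{(0)}(0)$ are bounded by $C$.
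\end{lem}
\begin{proof}
Let $e>0$. The Cameron--Martin formula, continued analytically, gives
\[
\E K^{(e)}(\psi+\zeta) = e^{\hal\mathsf C_k(0)}\,\E\big[e^{-i\zeta(y)}K^{(e)}(\psi+\zeta+i\mathsf C_k(\cdot-y))\big].
\]
The constant $i\mathsf C_k(0)$ produces a factor $m^{-e}$, and the rest of the shift is within the allowed complex neighborhood, by the choice of $H$. A complex field $h$ allowed at scale $k+1$ is equal on $D(y,\ell)$ to the constant $h(y)$, which costs $e^{He}$, plus a field of size $H/m$. The case $e<0$ is symmetric. By Lemma \ref{lem:reg}, and since $\mathsf q\geq4$, the charged components contribute at most $C\sum_{e\neq0}m^{1/2}(e^H/m)^{|e|}\leq Cm^{-3}$.

The neutral component ignores constants. Let $M := \max_{1\leq j\leq3}\ell'^{\,j}\sup_{D(y,\ell)}|\nabla^j(\psi+h)|$. Measured at scale $\ell$, the linear part of $\psi+h$ at $y$ has size $CM/m$, its quadratic part has size $CM/m^2$, and the remainder has size $CM/m^3$. We use Taylor's formula along the segment from $0$ to $\psi+h$, and bound the derivatives of $\tilde K^{(0)}$ by Cauchy's estimates and Lemma \ref{lem:reg}. The two errors are bounded by $e^{\hal\tilde Q_k(\psi)}$ times $CM/m$ and $C(1+M)^3/m^3$ respectively. By Sobolev's inequality $M^2\leq C+C E_{k+1}(\psi)\log m$, so the powers of $M$ are absorbed by $e^{\hal E_{k+1}(\psi)}$.
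\end{proof}

For a symmetric activity at scale $k$ on $\R^2$, let
\[
\Phi_k(h) := \ell_k^2\sum_{s\in S}\E K^{(0)}((0,s),\zeta_{\geq k}+h).
\]
This function is rotation invariant. We define the \textit{coordinates} of $K$ by
\[
\lambda := \Big(\Phi_k(0),\ -iD\Phi_k(0)\Big[\frac{|x|^2}{4\ell_k^2}\Big],\ \hal D^2\Phi_k(0)\Big[\frac{x_1}{\ell_k},\frac{x_1}{\ell_k}\Big]\Big).
\]
They are real by symmetry. By covariance and Cauchy's estimates,
\begin{equation}\label{coord}
|\lambda|\leq C\ell_k^2\max_s\|K(0,s)\|_k\leq C\delta_k\|K\|_k .
\end{equation}
We write $\lambda^k$ for the coordinates of $K_k$, and $D_k := \mathrm{diag}(m_k^2,1,1)$.

\begin{prop}\label{prop:step}
Assume that $\|K_k\|_k\leq1$. Then $|\lambda^{k+1}-D_k\lambda^k|\leq\delta_k^{1.05}$. If moreover $|\lambda^{k+1}|\leq\delta_{k+1}^{1.01}$, then $\|K_{k+1}\|_{k+1}\leq1$.
\end{prop}
\begin{proof}
The function $\Phi_{k+1}$ associated to $K^{\mathrm{lin}}$ is $h\mapsto m^2\sum_x\varpi(x)\Phi_k(h(x+\cdot))$. By rotation invariance $D\Phi_k(0)$ vanishes on affine functions. The coordinates of $K^{\mathrm{lin}}$ are thus exactly $D_k\lambda^k$, and the first claim follows from Lemma \ref{lem:rest} and \eqref{coord}.

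We now apply Lemma \ref{lem:contract} to each $K_k(x,s)$, whose norm is at most $C\delta\ell^{-2}$. Since $\ell\geq m$, we may evaluate all the derivatives of $\psi$ at $0$ rather than at $x$ without changing the size of the error. Under $\varpi$ the label $s-x$ is uniform, so the averaged Taylor polynomial is rotation invariant and does not depend on $s$. We get
\[
q^2\ell'^2K^{\mathrm{lin}}((0,s),\psi) = b_1+ib_2\ell'^2\Delta\psi(0)+b_3\ell'^2\,\nabla\psi(0)\cdot\nabla\psi(0)+O(\delta m^{-1}\log^2m).
\]
The coordinates of this polynomial are $(b_1+b_3\ell'^2\E|\nabla\zeta_{\geq k+1}(0)|^2,b_2,b_3)$, and $\ell'^2\E|\nabla\zeta_{\geq k+1}(0)|^2\leq C$. Hence $|b_i|\leq C|D_k\lambda^k|+C\delta m^{-1}\log^2m$, and
\[
\delta'\,\|K^{\mathrm{lin}}\|_{k+1}\leq C\big(|D_k\lambda^k|+\delta m^{-1}\big)\log^3m\leq\delta'/2 .
\]
We conclude with Lemma \ref{lem:rest}.
\end{proof}

\subsection{Choice of the parameters}
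\begin{prop}\label{prop:tune}
There is a choice of $\bt$, independent of $L$, such that $\|K_k\|_k\leq1$ for all $k$.
\end{prop}
\begin{proof}
\step{1}{The first coordinates}
Up to $o(1)$, the only simple polymers at scale $0$ are the items $e^{V_a}-1$. By \eqref{V} we may replace them by $V_a$, with an error $J^C\eta^2$ on the coordinates. The function $V_a$ is affine in $t_1,t_2$ and quadratic in $t_3$. On a linear field $\psi$ we have $\varphi=\psi$ and $v=\tau(\kappa^{-1/2}+O(e^{-cJ}))\nabla\psi$, so that
\[
\lambda^0_3 = \frac{1}{4\pi}\Big(1-\frac{\tau^2}{1-\theta}\Big)+O(\delta_0^{3/2}).
\]
Altogether $\lambda^0=\mathsf M\bt+O(\delta_0^{3/2})$, where
\[
\mathsf M\bt=\Big(t_1+c_Rt_3,\ t_2,\ -\frac{t_3}{2\pi\sqrt{1-\theta}}\Big),\qquad |c_R|\leq J^C .
\]
In particular $\|\mathsf M^{-1}\|\leq J^C$.

\step{2}{A fixed point}
Let $\chi$ be continuous with values in $[0,1]$, equal to $1$ on $[0,\hal]$ and to $0$ on $[\frac34,\infty)$. Put $\chi_k := \prod_{1\leq j\leq k}\chi(|\lambda^j|\delta_j^{-1.01})$. This product is taken to be $0$ as soon as one factor vanishes. By Proposition \ref{prop:step}, wherever $\chi_k\neq0$ we have $\|K_k\|_k\leq1$, and $e_k := \lambda^{k+1}-D_k\lambda^k$ is continuous in $\bt$ with $|e_k|\leq\delta_k^{1.05}$. Thus
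\[
\Theta(\bt) := \lambda^0+\sum_{k\geq0}\chi_k\,(D_0\cdots D_k)^{-1}e_k
\]
is continuous and equal to $\mathsf M\bt+O(\delta_0^{1.05})$. The map $\bt\mapsto\bt-\mathsf M^{-1}\Theta(\bt)$ sends the ball $|\bt|\leq\delta_0^{1.02}$ into itself. By Brouwer's theorem, $\Theta$ vanishes at some point.

At this point, suppose that $\chi_j=1$ for all $j<k$. Then $\lambda^k=-\sum_{j\geq k}\chi_j(D_k\cdots D_j)^{-1}e_j$, so that $|\lambda^k|\leq C\delta_k^{1.05}$ and $\chi_k=1$. By induction all the $\chi_k$ are equal to $1$. The bounds on $\T$ follow, since $K^{\mathrm{lin}}$ is the same as on $\R^2$ and Lemma \ref{lem:rest} holds in both cases.
\end{proof}

From now on $\bt$ has this value. Let $k_*$ be the last scale with $\ell_{k_*}\leq L/100$. The torus is covered by $Cm_{k_*}^2$ disks of radius $\ell_{k_*}$. So \eqref{RG}, \eqref{FK} and Lemma \ref{lem:reg} give
\begin{equation}\label{Z}
Z^{-1}\E F^1(\Psi) = q^2+O(m_{k_*}^2\delta_{k_*})\longrightarrow q^2\qquad\text{as }N\to\infty .
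\end{equation}

\subsection{Marked polymers}
A \textit{marked} polymer has a distinguished center at the origin, the mark. A marked functional is defined as in \eqref{FK}, except that exactly one polymer is marked and has an activity $K^\bullet$. The other polymers have activity $K_k$. If $n^\circ(\gamma)$ is the number of unmarked centers, we let
\[
\|K^\bullet\|^\bullet_k := \sum_\gamma\delta_k^{-n^\circ(\gamma)/10}\,\|K^\bullet(\gamma)\|_k .
\]
We assume that $K^\bullet$ is $2\pi/\mathsf q$-periodic on $\R^2$, and we write $K_k^\bullet=A_k+\cR_k$, where $A_k$ is a constant $A_k(s)$ on the simple polymer $(0,s)$ and vanishes on the others.

The renormalization map extends to marked functionals: the net of the marked polymer is required to contain the mark, and is not translated. It has at most $n^\circ/4$ unmarked points. The computation of Lemma \ref{lem:rest} now gives a factor $(Cm^2\delta^{0.07})^{n^\circ}$ for a cluster with $n^\circ$ unmarked centers in all. Therefore
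\begin{equation}\label{unmarked}
\text{the clusters with an unmarked center contribute at most }\delta^{1/20}\|K_k^\bullet\|_k^\bullet .
\end{equation}

\begin{prop}\label{prop:marked}
If $\|K^\bullet_j\|^\bullet_j<\infty$ for some $j$, there is $A_\infty:S\to\mathbb C$ with
\[
|A_\infty-A_j|\leq C\big(\|\cR_j\|^\bullet_j+\delta_j^{1/20}|A_j|\big),
\]
such that the expectation of the marked functional tends to $\sum_sA_\infty(s)$ as $N\to\infty$. At finite $N$, the same expression bounds the distance between this expectation and $\sum_sA_j(s)$.
\end{prop}
\begin{proof}
We let $A_{k+1}(s) := A_k(s)+\E\cR_k^{(0)}((0,s),\zeta)$. By \eqref{unmarked} and the first expansion of Lemma \ref{lem:contract},
\[
|A_{k+1}-A_k|\leq C\|\cR_k\|^\bullet_k,\qquad \|\cR_{k+1}\|^\bullet_{k+1}\leq m_k^{-1/2}\|\cR_k\|_k^\bullet+C\delta_k^{1/20}|A_k| .
\]
Thus $\|\cR_k\|^\bullet_k$ is summable, and $A_k$ converges with the stated bound. As in \eqref{Z}, the expectation is $\sum_sA_{k_*}(s)+O(\|\cR_{k_*}\|^\bullet_{k_*}+\delta_{k_*}^{1/2}|A_{k_*}|)$.
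\end{proof}

\section{Conclusion}\label{sec:concl}
\subsection{Proof of Theorem \ref{theo:main}}
\step{1}{Existence of the limit}
Let $O$ be a local observable, depending on $D(0,r)$. We repeat Section \ref{sec:prooffirst} for $F^O$, and treat $O$ as one more rough item, which is always present. Its centers are the wells of $D(0,r+1)$, and its mark is the origin. This writes $Z^{-1}\E F^O(\psi+\zeta_{-1})$ as a marked functional, with a norm bounded independently of $L$. By \eqref{SG}, \eqref{Z} and Proposition \ref{prop:marked},
\[
\EN[O]\longrightarrow q^{-2}\sum_sA^O_\infty(s).
\]
These limits define a point process $\bar P$, by the Vitali--Hahn--Saks theorem. It is $\Lambda_0$-invariant and has intensity at most $1$.

Let $O_s$ be the indicator that the origin is $\beta^{-9/20}$-correct with label $s$. It depends only on $I$ and on the labels, so its item needs no center besides the mark and is not rough. We then have $A_0=\1_{\{s\}}$ and $\|\cR_0\|_0^\bullet\leq\delta_0^{1/2}$, hence
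\begin{equation}\label{As}
A_\infty^{O_s}=\1_{\{s\}}+O(\delta_0^{1/20}).
\end{equation}

\step{2}{Two distant observables}
Let $O'$ be another local observable, and $O'_y$ its translate by $y\in\Lambda$. We claim that
\begin{equation}\label{two}
\lim_{|y|\to\infty}\bar P[O\,O'_y] = q^{-2}\sum_sA^O_\infty(s)A^{O'}_\infty(s).
\end{equation}
There are now two marks, at $0$ and $y$, and we keep both of them in the nets. Polymers with one mark evolve exactly as in Step 1. By covariance, the mark at $y$ has the constants $A_k^{O'}$. The bound \eqref{unmarked} also holds for the clusters containing both marks, with the norm of the doubly marked activity plus the product of the two singly marked norms on the right-hand side.

Let $j$ be the last scale with $10\ell_j<|y|$. Up to scale $j$, a doubly marked polymer must have an unmarked center. So the doubly marked activity at scale $j$ is $O(\delta_{j-1}^{1/20})$. At scale $j+1$ the two marks always belong to the same polymer. Its activity is $A^O_j(s)A^{O'}_j(s')$ if it has no other center and if the labels around the marks are $s$ and $s'$, up to an error whose norm tends to $0$ as $j\to\infty$.

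In the next step we drop the second mark from the nets, as we may since $|y|\leq\ell_{j+2}/4$. The matching of labels forces $s=s'$ in the main term. We obtain a functional with one mark, such that $A_{j+2}-A^O_jA_j^{O'}$ and $\cR_{j+2}$ tend to $0$. Proposition \ref{prop:marked} gives \eqref{two}.

\step{3}{Ergodic components}
Let $\mathcal I$ be the $\sigma$-algebra of $\Lambda$-invariant events. By the mean ergodic theorem, the left-hand side of \eqref{two} is the scalar product of $\bar P[O|\mathcal I]$ and $\bar P[O'|\mathcal I]$ in $L^2(\bar P)$. The right-hand side is a bilinear form of rank at most $q^2$. Hence $\bar P$ has at most $q^2$ ergodic components. Since \eqref{two} is a true limit, $O'_y$ converges weakly to $\bar P[O'|\mathcal I]$, and each component is mixing.

By \eqref{As} and \eqref{two}, $\sum_s\bar P[\bar P[O_s|\mathcal I]^2]\geq1-C\delta_0^{1/20}$, while $\sum_sO_s\leq1$. So some component gives probability at least $1-C\delta_0^{1/20}$ to some $O_s$. Since $\bar P$ is $\Lambda_0$-invariant, we may translate it into a component $P$ with
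\[
P[O_0]\geq1-C\delta_0^{1/20}.
\]
The $q^2$ translates of $P$ are components of equal weight. They are distinct, because $P^s[O_s]=P^0[O_0\text{ at }-s]$ and the wells of $D(0,1)$ all have the label of the origin, with high probability. Indeed, the estimate \eqref{As} and the argument above apply equally to the event that all the wells of $D(0,2)$ are correct with label $s$, whose item needs only the mark as a center. The translates therefore exhaust $\bar P$, and as distinct ergodic measures they are mutually singular. Finally, $\bar P$ does not depend on $R$, and we may let $R\to\infty$ as $\beta\to\infty$. This gives the last statement. \qed

\subsection{Proof of Theorem \ref{theo:CLT}}
\step{1}{Shifting the field}
Let $h$ be real and smooth, and let $\tilde f := \sqrt\beta\,\rho*Th$. Taking $O=\exp(i\int\tilde f\,(d\omega-dx))$ in \eqref{FO} amounts to replacing $\psi$ by $\psi+h$ in the integral over $\omega$. We shift $\Psi$ by $-h$ and then use the Cameron--Martin formula, which gives
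\begin{equation}\label{shift}
\EN\big[e^{i\int\tilde f(d\omega-dx)}\big] = \exp\Big(\frac{1}{4\pi}\int|\nabla T^2h|^2-|\nabla Th|^2\Big)\frac{\E F^1(\Psi+T^2h)}{\E F^1(\Psi)} .
\end{equation}
The kernel of $\rho*T$ has compact support and is rotation invariant. So there is a constant $c_2$ such that $h := (\tau\sqrt\beta)^{-1}(f_r-c_2\Delta f_r)$ gives $\tilde f=f_r+O(r^{-4})$. The error is supported in a disk which contains $O(r^2)$ particles on average, and it is thus negligible. With this $h$, the first factor in \eqref{shift} tends to
\[
\exp\Big(-\frac{1-\tau^2}{4\pi\beta}\int|\nabla f|^2\Big).
\]

\step{2}{The ratio tends to one}
Choose $C_f$ such that $T^2h$ is supported in $D(0,C_fr/10)$, and let $j\leq k_*$ be the last scale with $\ell_j\leq C_fr$. Then $j\to\infty$. After multiplying $f$ by a small constant, we have $\ell_j^i|\nabla^iT^2h|\leq H/2$ for $1\leq i\leq3$. The numerator in \eqref{shift} is $Z\,\E F_{K_j}(\zeta_{\geq j}+T^2h)$.

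If $j=k_*$, it is $Z(q^2+o(1))$, as in \eqref{Z}. Otherwise we perform one more step with the activities $K_j(\gamma,\psi+T^2h)$, adding to the nets a mark at the origin. The estimates are unchanged, because the complex fields allowed at scale $j+1$ use only a fraction $1/m_j$ of the bounds on derivatives at scale $j$. Every polymer which feels $h$ joins the cluster of the mark. We thus get a marked functional with $A_{j+1}=1$ and $\|\cR_{j+1}\|^\bullet_{j+1}\leq C\delta_j^{1/20}$. By Proposition \ref{prop:marked} and \eqref{Z}, the ratio in \eqref{shift} tends to $1$.

\step{3}{Conclusion}
The characteristic functions converge to a Gaussian one in a neighborhood of $0$. This implies tightness. It also identifies every limit point, since an analytic characteristic function is determined by its values near $0$. The theorem holds with $\varepsilon(\beta) := \tau^{-2}$. This number is determined by the limiting law, so it does not depend on $R$. As $\tau^2=1-\theta+O(\delta_0)$, letting $R\to\infty$ as $\beta \to \infty$ gives $\varepsilon(\beta)\to(1-\theta)^{-1}=1+2\pi/\kappa$. \qed

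\subsection{Proof of Corollary \ref{coro}}
The first point follows from the ergodic theorem, with $\mathsf b_\beta(G) := P[\sum_{x\in\omega\cap C_0}e^{iG\cdot x}]$, where $C_0$ is the hexagonal cell of the origin. This cell contains at most one particle on average. With probability tending to $1$ it contains exactly one, at distance at most $\beta^{-9/20}$ from the origin. Hence $\mathsf b_\beta(G)\to1$. The second point is proven in Section \ref{sec:beta2}. \qed

\section{Additional proofs}\label{sec:add}
\subsection{Proof of Lemma \ref{lem:reg}}\label{sec:proofreg}
On the Fourier side, $E_j^{\R^2}$ is bounded by the squared Cameron--Martin norm of $\zeta_{\geq j}$, multiplied by $\theta+CJ^{-2}$ if $j=-1$ and by $C/\log m_j$ if $j\geq0$. The same is true on $\T$. The sum of these constants is at most $\theta' := (1+\theta)/2$ when $R$ is large. Hence, for all fields $\eta_j$,
\begin{equation}\label{subcrit}
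\sum_{j\geq-1}E_j^X\Big(\sum_{i\geq j}\eta_i\Big)\leq\theta'\sum_{i\geq-1}\|\eta_i\|_{(i)}^2 .
\end{equation}
This has two consequences. First, $Q_k^X$ is at most $\theta'$ times the squared Cameron--Martin norm of $\zeta_k$, and also of $\zeta_{\geq k}$. Second, the inequality $|x+y|^2\leq|x|^2/(1-\theta')+|y|^2/\theta'$ gives $Q_k^X\leq(1-\theta')^{-1}\sum_{j\leq k}E_j^X$.

Now let $\zeta$ be a Gaussian field with Cameron--Martin norm $\|\cdot\|$, and let $Q\leq\theta'\|\cdot\|^2$ be a non-negative quadratic form. Completing the square and using $-\log(1-x)\leq Cx$ on $[0,\theta']$ for the determinant, we have
\begin{equation}\label{gauss}
\E\, e^{\hal Q(\psi+\zeta)}\leq e^{C\,\E Q(\zeta)}\exp\Big(\hal\sup_\eta\big[Q(\psi+\eta)-\|\eta\|^2\big]\Big).
\end{equation}
For $Q=Q_k^X$ and $\zeta=\zeta_k$, the supremum is $\tilde Q_k^X(\psi)$ by definition. Moreover $\sum_{j\leq k}\E E_j^X(\zeta_{\geq k})\leq Cn$, and $\zeta_k$ satisfies the same bound. This proves the two estimates.

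Non-negativity and monotonicity are clear from the definition. For additivity, note that the restrictions of $\zeta_j$, $j<k$, to the $R$-neighborhoods of two sets at distance $8\ell_k$ are independent. The supremum defining $Q_k$ therefore splits. \qed

\subsection{Small perturbations of the interaction}
\begin{lem}\label{lem:small}
Let $w$ be even, with $|\nabla^jw(x)|\leq\sigma(1+|x|)^{-10}$ for $0\leq j\leq2$. Then $|\cW_w(\omega)|\leq C\sigma\cD(\omega)$.
\end{lem}
\begin{proof}
Let $r_a$ be the distance from a well $a$ to the defective wells, and let $\mathsf n$ be the number of these. We have $\sum_a(1+r_a)^{-8}\leq C\mathsf n$.

Call a pair of occupied non-defective wells $a,a'$ \textit{regular} if $|a-a'|\leq\hal\min(r_a,r_{a'})$. Such wells have the same label, and all the $a'\in a+\Lambda$ with $|a-a'|\leq r_a/4$ form a regular pair with $a$. For regular pairs we expand $w$ in the displacements of the two particles. The terms of order two are bounded by $C\sigma\sum_x\dist(x,\Lambda_0)^2$. The terms of order zero and one attached to $a$ differ from those of the perfect lattice by at most $C\sigma(1+r_a)^{-8}$, and for the perfect lattice the term of order one vanishes.

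The hexagonal cells of the occupied non-defective wells are disjoint, and they cover all the points at distance at least $3$ from the defective wells. So the number of these wells is $N+O(\mathsf n)$.

In any other pair, both wells are within distance $C(1+|a-a'|)$ of a defective well. Using $2n_an_{a'}\leq n_a^2+n_{a'}^2$, and $n_a\leq1$ for a non-defective well, we see that these pairs contribute at most $C\sigma\sum_{y\text{ defective}}(1+n_y)^2$.
\end{proof}

\subsection{The case $\beta=2$}\label{sec:beta2}
We use the determinantal structure of the doubly periodic gas, see \cite{Fo}. Consider a holomorphic line bundle of degree $N$ on $\T$, with a metric of constant curvature, and a basis $\mathsf s_1,\dots,\mathsf s_N$ of its sections. By Abel's theorem there is $x_0\in\T$ such that $\det(\mathsf s_j(x_i))$ vanishes, as a function of $x_i$, exactly at the other points and where $\sum_jx_j=x_0$. Every $x_0$ arises from some bundle. Comparing Laplacians of logarithms in each variable gives
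\[
\|\det(\mathsf s_j(x_i))\|^2 = \text{const}\cdot\exp\Big(-2\sum_{i<j}g_L(x_i-x_j)-2g_L\Big(\sum_jx_j-x_0\Big)\Big).
\]
We multiply by $\prod_ie^{-2U(x_i)}$ and integrate over $x_0$. This shows that $\mathbb P^2_N$ is a mixture of determinantal processes whose kernels are orthogonal projections.

If $q$ divides $L$, a translation by $\Lambda_0$ does not change $\sum_jx_j$ in $\T$. Each of these processes is then $\Lambda_0$-invariant, with mean density $1$. Since $G\in\Lambda^*\setminus q\Lambda^*$, the mean of $\sum e^{iG\cdot x}$ over any cell of $\Lambda$ vanishes, so its mean over $D(0,r)$ is $O(r)$. Its variance is at most the expected number of points in $D(0,r)$, which is $O(r^2)$. This proves the second point of Corollary \ref{coro}. \qed

\end{document}
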